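\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\rz}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Beta}{{\rm Beta}}

\begin{document}
\title{Beta coalescents as genealogies of branching Brownian motion with selection conditioned on its speed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the $N$-particle branching Brownian motion with selection, conditioned to advance at an atypical speed during an arbitrarily long time. The main result states that its genealogy converges, on the time scale $\log^3N$, to the beta coalescent with parameters $1$ and $b$. The parameter $b\in(0,\infty)$ is an explicit function of the speed. This confirms, for this model, a prediction of Brunet and Derrida. We also determine the large deviation rate of the speed at the order $\log^{-3}N$. The proofs use product martingales built from oscillating travelling waves, a one-sided bound on the leftmost particle, and a regeneration structure with exponential moments that are uniform in $N$.

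\vspace{2mm}
\noindent Keywords: beta coalescent; branching Brownian motion; selection; large deviations; Gibbs conditioning; travelling wave; L\'evy process.

\vspace{2mm}
\noindent 2020 Mathematics Subject Classification: Primary 60J90, 60J80; Secondary 60F10, 92D15.
\end{abstract}

\section{Introduction}

A $\Lambda$-coalescent \cite{Pit,Sag} is a partition-valued Markov process in which, while $k$ blocks are present, each collection of $j\ge2$ of them merges at rate $\int u^{j-2}(1-u)^{k-j}\Lambda({\rm d}u)$. M\"ohle and Vetter \cite{MV} proved that the centred logarithm of the number of blocks converges to an Ornstein--Uhlenbeck type process if $\Lambda$ is close to a multiple of Lebesgue measure near the origin. Their principal example is $\Lambda=\Beta(1,b)$, with density $b(1-u)^{b-1}$. This family leads from the star-shaped coalescent ($b\to0$) through the Bolthausen--Sznitman coalescent \cite{BS} ($b=1$) to Kingman's coalescent ($b\to\infty$). The present article is concerned with the populations whose genealogy it describes.

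Brunet, Derrida, Mueller and Munier \cite{BDMM06,BDMM07} considered populations of size $N$ in which fitness performs a random walk along lineages and only the $N$ fittest individuals survive. They predicted that the genealogy lives on the time scale $\log^3N$ and follows the Bolthausen--Sznitman coalescent. Brunet and Derrida \cite{BD12} then asked what happens if such a population is conditioned on its speed of adaptation. For an exactly solvable model they found the $\Beta(1,b)$ family. Supported by simulations and a phenomenological argument, they conjectured that this answer is universal. Maillard \cite{Mai12} lists a rigorous version for the $N$-particle branching Brownian motion ($N$-BBM) among the open problems on that process.

The rigorous literature concerns solvable models, see for example \cite{CM}, or typical behaviour. B\'erard and Gou\'er\'e \cite{BG} obtained the correction of order $\log^{-2}N$ to the speed of the $N$-particle branching random walk. Berestycki, Berestycki and Schweinsberg \cite{BBS} found the Bolthausen--Sznitman coalescent in branching Brownian motion absorbed at a fixed line. Maillard \cite{Mai16} showed, for a particular initial condition, that the position of the $N$-BBM converges to a L\'evy process on the time scale $\log^3N$. Berestycki and Tough \cite{BT} identified the limit of its stationary profile. Deviations of the speed of order one are studied in \cite{DS}.

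Theorem \ref{thm:main} below proves the prediction of \cite{BD12} for the $N$-BBM and all $b>0$. Theorem \ref{thm:ld} gives the associated large deviation rate. The duration $t$ of the conditioning may be arbitrarily large compared with $N$, and the conditioning event has probability exponentially small in $t/\log^3N$. A limit theorem on the time scale $\log^3N$ does not control such events, because rare configurations could let the front lose ground at little cost. Section \ref{sec:exp} rules this out.

Several ideas come from earlier work. The sine weights and the level $\log N+3\log\log N$ are those of \cite{BDMM06,BBS}. Product martingales go back to McKean \cite{McK} and Neveu \cite{Nev}. The bound on the leftmost particle is a particle version of the fact that the tail function in the associated free boundary problem \cite{BBP} is a subsolution of the linear equation. The final step follows the pattern of the Gibbs conditioning principle \cite{DZ}.

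Section \ref{sec:res} contains the results and Section \ref{sec:lim} describes the limiting process. In Section \ref{sec:mart} we introduce the martingales and bound the leftmost particle. Section \ref{sec:exp} cuts the process into blocks with uniform exponential moments, and Section \ref{sec:block} identifies the limit on a fixed number of blocks. The theorems are proved in Section \ref{sec:proof}. Two analytic lemmas are proved in the appendix.

\vspace{2mm}
\noindent\textbf{Notation.} We write $[n]=\{1,\dots,n\}$, $x^\pm=\max(\pm x,0)$, and $\Psi$ for the digamma function. Constants $c,C\in(0,\infty)$ may depend on fixed parameters, but not on $N$, on time or on the configuration. The relation $f\asymp g$ means $cg\le f\le Cg$. Estimates are asserted for sufficiently large $N$, and $o(1)$ is deterministic and uniform.

\section{Results}\label{sec:res}

The $N$-BBM consists of particles $X_1(t),\dots,X_N(t)$ that move as independent Brownian motions with generator ${\rm d}^2/{\rm d}x^2$. Each particle splits into two at rate $1$, and at that moment the leftmost particle is removed. For standard Brownian motions divide all positions by $\sqrt2$. In this section all particles start at $0$. Put $R(t):=\max_iX_i(t)$.

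The equation $V''-2V'+V-V^2=0$ has an increasing solution with limits $0$ and $1$, unique up to translation. Exactly one translate satisfies $V(x)=-Axe^x+o(e^x)$ as $x\to-\infty$ for some $A>0$, see the appendix. Put $\kappa:=2\pi^2/A$ and
\begin{gather*}
\bar v_N:=2-\frac{\pi^2}{\log^2N}+\frac{6\pi^2\log\log N}{\log^3N},\qquad
G(\beta):=2\pi^2\beta\big(\Psi(1+\beta)+\log\kappa\big),\quad\beta>-1,\\
c_b:=-G'(b-1)=-2\pi^2\big(\log\kappa+\Psi(b)+(b-1)\Psi'(b)\big),\qquad b>0.
\end{gather*}
The map $b\mapsto c_b$ is a decreasing bijection from $(0,\infty)$ onto $\rz$.

\vspace{2mm}
\noindent\textbf{Assumption A.} The number $b>0$ is fixed, $\beta:=b-1$, $t_N/\log^4N\to\infty$, and $v_N=\bar v_N+(c_b+o(1))/\log^3N$.
\vspace{2mm}

\noindent Define $E_N:=\{\beta(R(t_N)-v_Nt_N)\le0\}$. For $b>1$ this event says that the population is slower than $v_N$, and for $b<1$ that it is faster. Let $\pr^b_N$ be either of the two laws
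\[
\pr(\,\cdot\mid E_N)\qquad\text{or}\qquad\frac{\E(e^{-\beta R(t_N)};\,\cdot\,)}{\E\,e^{-\beta R(t_N)}}.
\]
The second one is the ensemble of \cite{BD12,Mai12}. Choose a time uniformly in $[0,t_N]$, independently of the process, and sample $n$ particles uniformly at that time. For $s\ge0$ let $\Pi_N(s)$ be the partition of $[n]$ in which two indices share a block if the two particles have the same ancestor $sb\log^3N/(2\pi^2)$ time units earlier (at time $0$, if that time is negative).

\begin{theorem}\label{thm:main}
Suppose that Assumption A holds. Under $\pr_N^b$ the finite-dimensional distributions of $(\Pi_N(s))_{s\ge0}$ converge as $N\to\infty$ to those of the $\Beta(1,b)$-coalescent restricted to $[n]$. Moreover, the conditional finite-dimensional distributions of $\Pi_N$, given the $N$-BBM and its genealogy, converge in $\pr_N^b$-probability to the same limit.
\end{theorem}

\begin{example}
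Under $\pr_N^b$ the coalescence time of two particles is asymptotically exponential with mean $b\log^3N/(2\pi^2)$. In the limiting tree of three particles, the first merger involves all three lineages with probability $1/(3b+1)$. Thus slow populations have long, nearly binary genealogies, and fast populations have short, nearly star-shaped ones.
\end{example}

\begin{theorem}\label{thm:ld}
Suppose that Assumption A holds. Then, as $N\to\infty$,
\begin{gather*}
\frac{\log^3N}{t_N}\log\E\,e^{-\beta(R(t_N)-\bar v_Nt_N)}\to G(\beta),\\
\frac{\log^3N}{t_N}\log\pr(E_N)\to-\mathcal I(b):=-2\pi^2(b-1)^2\Psi'(b).
\end{gather*}
\end{theorem}

\begin{remark}
1. There is no upper bound on $t_N$, so both theorems also hold if one lets first $t\to\infty$ and then $N\to\infty$. The lower bound on $t_N$ makes the width of the cloud, which is of order $\log N$, negligible.

2. For $b=1$ there is no conditioning, and Theorem \ref{thm:main} reduces to the prediction of \cite{BDMM07}. The proof covers this case, but the subject of this article is $b\ne1$.

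3. Theorem \ref{thm:main} concerns a typical sampling time. No claim is made about a sample taken exactly at time $t_N$.

4. Let $\psi_b(x)=b((1-b)\Psi(b)-(1-b-ix)\Psi(b+ix))$ be the exponent of the L\'evy process that drives the Ornstein--Uhlenbeck type limit of \cite{MV} for the $\Beta(1,b)$-coalescent. Then $G(\beta+ix)-G(\beta)=2\pi^2(\psi_b(x)/b+ix\log\kappa)$. Up to sign, drift and time unit, their driving process is therefore the tilted limit of the front position.
\end{remark}

\section{The limiting process}\label{sec:lim}

Take a Poisson process of points $(t,u)$ in $(0,\infty)\times(0,1)$ with intensity $2\pi^2u^{-2}\dd t\dd u$. It drives two processes. The first is a L\'evy process $\xi$, started at $0$, with jumps $-\log(1-u)$; it is the process found in \cite{Mai16}. The second is a Fleming--Viot process $p$ on finitely many colours, which jumps to $(1-u)p+ue_j$ with probability $p_j$. With $a_0:=-2\pi^2(1+\Psi(1)+\log\kappa)$, the generator of $(\xi,p)$ is
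\[
\cG F=a_0\partial_\xi F+2\pi^2\!\int_0^1\!\sum_jp_j\big[F(\xi-\log(1-u),(1-u)p+ue_j)-F-u\partial_\xi F\big]\frac{{\rm d}u}{u^2}.
\]
We use the standard backward description \cite{DK,BLG}. Given the points, the colours of a sample from $p_t$ are obtained by tracing lineages back in time. At a point $(t',u)$ each lineage takes part in a merger with probability $u$. The lineages left at time $0$ are coloured independently according to $p_0$.

We identify $(\xi,p)$ with the vector $z=e^\xi p$ and write $|z|=\sum_jz_j$. The operator $\cG$ commutes with dilations of $z$. Let $\mathcal D$ be the linear span of the functions $|z|^{ix}f(p)$, where $x\in\rz$ and $f$ is a polynomial. For fixed $x$ and bounded degree these functions form a finite-dimensional space that is invariant under $\cG$.

\begin{lemma}\label{lem:lim}
(a) For $\beta=b-1>-1$ we have $\E e^{-\beta\xi_T}=e^{TG(\beta)}$. Under the weight $e^{-\beta\xi_T-TG(\beta)}$ the lineages follow, on $[0,T]$, the $\Lambda$-coalescent with $\Lambda=(2\pi^2/b)\Beta(1,b)$.

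(b) For $\lambda$ with positive entries, $\cG e^{-\lambda\cdot z}=2\pi^2e^{-\lambda\cdot z}\sum_j\lambda_jz_j\log(\kappa\lambda_j|z|)$.

(c) For $F\in\mathcal D$ the pair $(F,\cG F)$ is a bounded limit, locally uniform on $\{z\ne0\}$, of pairs in the uniform closure of the span of the pairs $(e^{-\lambda\cdot z},\cG e^{-\lambda\cdot z})$.
\end{lemma}

\begin{proof}
(a) Use $\int_0^1((1-u)^\beta-1+\beta u)u^{-2}\dd u=\beta(\Psi(1+\beta)-\Psi(1)-1)$. The weight multiplies the Poisson intensity by $(1-u)^\beta$.

(b) Substitute $x=|z|u/(1-u)$ and use
\[
\int_0^\infty\Big(e^{-\lambda x}-1+\frac{\lambda rx}{r+x}\Big)\frac{{\rm d}x}{x^2}=\lambda\big(\log(\lambda r)-\Psi(1)-1\big).
\]

(c) Since $\sum_jp_j=1$, it suffices to treat $F=|z|^{ix}p^{\mathbf n}$ for a multi-index with $|\mathbf n|\ge1$. Put $F_0(z)=z^{\mathbf n}e^{-|z|}$. Differentiating (b) in $\lambda$ shows that $(F_0,\cG F_0)$ and its dilations lie in the closure, and that both functions are bounded by $C|z|^{1/2}e^{-|z|/2}$. Now let $M\to\infty$ in $\Gamma(|\mathbf n|-ix)^{-1}\int_{1/M}^MF_0(rz)r^{-ix-1}\dd r$.
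\end{proof}

\section{Martingales and the leftmost particle}\label{sec:mart}

From here to the end of Section \ref{sec:block} the initial configuration is arbitrary unless stated otherwise.

\subsection{Weights}

For $L'>\pi$ put $k=\pi/L'$, $\mu=\sqrt{1-k^2}$ and
\[
\cL f=f''-2\mu f'+f,\qquad\rho(y)=e^{\mu(y-L')},\qquad S(y)=k^{-1}\rho(y)\sin ky.
\]
Let $\vartheta(y)=(1+\min(y,L'-y))e^{y-L'}$ for $0\le y\le L'$ and $\vartheta(y)=1$ for $y\ge L'$. This function is nondecreasing in $y$ and nonincreasing in $L'$.

\begin{lemma}\label{lem:wave}
For large $L'$ there are a smooth bounded function $w<1$ and a number $A_{L'}$, with $A_{L'}\to A$ as $L'\to\infty$, such that $\cL w=w^2$, $w(0)=0$ and
\[
|w-A_{L'}S|+|w'-A_{L'}S'|\le C\rho(y)e^{-(L'-y^+)/2},\qquad y\le L'.
\]
The function $\varphi:=-\log(1-w)$ satisfies $\varphi'\asymp\vartheta$ on $[0,\infty)$. The constants do not depend on $L'$.
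\end{lemma}

In particular $w$ increases on $[0,\infty)$, and $w\asymp\vartheta$ on $[1,\infty)$. Put $\tilde w:=w1_{[0,\infty)}$ and $\tilde\varphi:=\varphi1_{[0,\infty)}$. We add the index $L'$ when needed. Symbols without an index refer to $L'=L$, where $L=\log N+3\log\log N+o(1)$ is defined by $e^{\mu L}=NL^3$. Thus
\[
N\rho(y)=L^{-3}e^{\mu y},\qquad2\mu=\bar v_N+o(L^{-3}).
\]
Put $\ell:=L^2\log L$ and $y_i(t):=X_i(t)-2\mu t$. For a configuration define $\gamma:=\min_iy_i$ and
\[
Z:=\sum_i\tilde w(y_i),\quad q:=\sum_iw(y_i)^2,\quad Y:=\sum_i\min(\rho(y_i),1),\quad U:=\sum_{y_i<L/2}\rho(y_i).
\]
A quantity \emph{in the frame $a$} is computed from the positions $y_i-a$. The \emph{front} $g$ is the unique frame in which $Z=1/2$. Lemma \ref{lem:wave} has the following elementary consequences.

\begin{itemize}
\item[(W1)] $N|w(y)|\le CL^{-3}$ for $y\le1$, so $\sum_iw(y_i)=Z+O(L^{-3})$. Moreover $L^3Nw(y)=Aye^y+o(1)(1+|y|e^y)$ for $y\le5\log L$.
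\item[(W2)] $|w(y+x)|\le C(1+|x|)e^{\mu x}(\tilde w(y)+N^{-1}L^{-3})$ for $y\le L+O(1)$ and all $x$. For fixed $x$ and all $y$, $|w(y+x)-e^{\mu x}w(y)|+w(y)^2\le C\min(\rho(y),1)$.
\item[(W3)] Let $Z$ be bounded by a fixed constant. Then $\gamma\le4\log L$, $U\le C/\log L$ and $Y\le C(1/\log L+Lq)$. In the frame $a$ the value of $U$ is at most $e^{a^-}U+C/L$.
\item[(W4)] $0\le\max_iy_i-g\le L+C$. If $|g|$ is bounded by a fixed constant, then $Z\asymp1$. If $Z\ge K\ge1$, then $g\ge\frac12\log K-C$.
\item[(W5)] If $g\le0$ and $a\ge L-L'\ge2$, then $\prod_i(1-\tilde w_{L'}(y_i-a))\ge c$.
\end{itemize}
For the bounds on $U$ and $Y$ in (W3), split the particles at $\log L$ and $L-\log L$. The left group contributes at most $N\rho(\log L)\le L^{-2}$, and $\rho\le Cw/\log L$ in the middle. For (W5) note that $y_i\le L+C$, whence $\tilde\varphi_{L'}(y_i-a)\le C\tilde w(y_i)$.

\subsection{Martingales}

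A \emph{colouring} gives each particle, at some time, one of finitely many colours, which are then inherited. Let $\nu_t$ be the counting measure of the positions $y_i(t)$ of one colour, and let $I_t$ indicate that the leftmost particle has this colour. If $f(t,y)$ is bounded, $C^1$ and piecewise $C^2$ in $y$, with bounded derivatives, It\^o's formula gives
\begin{equation}\label{eq:ito}
{\rm d}\langle f,\nu_t\rangle=\langle(\partial_t+\cL)f,\nu_t\rangle\dd t-Nf(t,\gamma_t)I_t\dd t+{\rm d}M_t .
\end{equation}
Here $M$ is a martingale whose bracket grows at rate at most $2\sum_i(f^2+f'^2)(y_i)+2Nf(\gamma)^2$.

Next let $P=\prod_i(1-w_i)$ with $w_i=w(y_i+\theta)$, where $\theta$ may depend on the colour. Let $w_*$ be the value of $w_i$ at the leftmost particle. Since $\cL w=w^2$, the motion contributes $P\sum_iw_i$ to the drift $\cA P$ of $P$. The branchings contribute $P\sum_i((1-w_i)/(1-w_*)-1)$. Hence
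\begin{equation}\label{eq:prod}
\cA P=P\,\frac{w_*}{1-w_*}\Big(N-\sum_iw_i\Big).
\end{equation}
The same formula holds for $w_i=w_{L'}(y_i+\theta+2(\mu-\mu_{L'})t)$. With $\tilde w_{L'}$ in place of $w_{L'}$ it holds up to a nonincreasing local time term, because $1-\tilde w_{L'}$ has a concave kink at $0$.

For the rest of this section fix $K$, assume $Z_0\le K$, and put $\tau:=\inf\{t:Z_t\ge K\}$ and $Q_t:=\int_0^{t\wedge\tau}q_s\dd s$. Note that $Z\le K+1$ on $[0,\tau]$. For fixed $a$ let $\zeta$ be a smooth cutoff of fixed shape that decreases from $1$ to $0$ on $[L+a-1,L+a]$. We take $a=0$ unless stated otherwise. Call $f$ \emph{dominated} if $|f|+|f'|\le C(|w|+N^{-3/5})$ on $(-\infty,L+a]$.

Let $f$ be dominated and let $\sigma\le\sigma'\le\tau$ be stopping times with $\sigma'-\sigma\le L^4$. Write $\Delta Q=Q_{\sigma'}-Q_\sigma$. Then \eqref{eq:ito} yields
\begin{equation}\label{eq:cut}
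\big[\langle\zeta f,\nu_s\rangle\big]_\sigma^{\sigma'}=\int_\sigma^{\sigma'}\!\langle\zeta(\partial_s+\cL)f,\nu_s\rangle\dd s-N\!\int_\sigma^{\sigma'}\!f(s,\gamma_s)I_s\dd s+\cR,
\end{equation}
where $\cR=M_{\sigma'}-M_\sigma+O(\Delta Q)$. The martingale has bounded jumps, and its bracket increases by at most $C(\Delta Q+N^{-1/6})$. Indeed, the terms containing derivatives of $\zeta$ are bounded and are supported where $w\ge c$. The same bound on the bracket holds in \eqref{eq:ito} for $f=w$. We use the letter $\cR$ for any error term of this form.

The function $\chi(y):=(1-y/L)\cos ky$ satisfies
\begin{equation}\label{eq:chi}
\chi''+k^2\chi=2kL^{-1}\sin ky,\qquad\text{so that}\qquad\cL(\rho\chi)=2\pi^2L^{-3}S.
\end{equation}
Since $L\rho\chi$ is dominated, \eqref{eq:cut} gives
\begin{equation}\label{eq:flux}
\frac1{L^3}\int_\sigma^{\sigma'}\!e^{\mu\gamma_s}\chi(\gamma_s)I_s\dd s=\frac{2\pi^2}{L^3}\int_\sigma^{\sigma'}\!\langle\zeta S,\nu_s\rangle\dd s-\big[\langle\zeta\rho\chi,\nu_s\rangle\big]_\sigma^{\sigma'}+\frac{\cR}L .
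\end{equation}
Here $|\langle\zeta S,\nu\rangle|\le C$ and $-C/L\le\langle\zeta\rho\chi,\nu\rangle\le C(U+1/L)$. Also $e^{\mu\gamma}\chi(\gamma)=e^\gamma+o(1)(1+e^\gamma)$ for $\gamma\le4\log L$. With a single colour we obtain
\begin{equation}\label{eq:fluxbd}
L^{-3}\int_\sigma^{\sigma'}e^{\gamma_s}\dd s\le C\Big(U_\sigma+\frac{\sigma'-\sigma}{L^3}+\frac{1+|\cR|}L\Big).
\end{equation}

\begin{lemma}\label{lem:Q}
If $\sigma'-\sigma\le L^3/\log L$, then all moments of $\Delta Q$ and $\cR$ are bounded.
\end{lemma}

\begin{proof}
By (W1) and (W3), $Nw(\gamma)\le CL^{-3}(1+e^\gamma\log L)$ before $\tau$, and $U_\sigma\le C/\log L$. So \eqref{eq:fluxbd} gives $N\int_\sigma^{\sigma'}w(\gamma_s)\dd s\le C(1+|\cR|\log L/L)$. Now \eqref{eq:ito} with $f=w$ shows that $\E(\Delta Q\mid\mathcal F_\sigma)\le C+o(1)\E(\Delta Q\mid\mathcal F_\sigma)$. Thus $\E(\Delta Q\mid\mathcal F_\sigma)\le C$. The same bound holds from every stopping time between $\sigma$ and $\sigma'$, whence $\E(\Delta Q)^p\le p!\,C^p$. The claim on $\cR$ follows from the Burkholder--Rosenthal inequality.
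\end{proof}

\subsection{The leftmost particle}

Let $h\ge0$ be smooth with compact support in $(0,L/6)$ and put $u_0(y):=e^{-\mu y}h(y)$. Assume that $\int yu_0(y)\dd y+\sup|u_0'|\le C$. Extend $u_0$ from $[0,L]$ to an odd $2L$-periodic function, and let $u(r,y)$ solve $\partial_ru=u''+k^2u$ with $u(0,\cdot)=u_0$. Then $u\ge0$ on $[0,L]$ and $u(r,0)=u(r,L)=0$. Put
\[
m_h:=\int_0^Lu_0(y)k^{-1}\sin ky\dd y,\qquad\omega(r):=(1+r)^{-3/2}+L^{-3}.
\]
Note that $\int_0^\ell\omega\le C$.

\begin{lemma}\label{lem:heat}
For $0\le r\le\ell$ we have $|u'(r,y)|\le C\omega(r)$ for all $y$, and $|u'(r,y)|\le CL^{-3}$ for $L/3\le y\le L$. Moreover
\[
N^{-1}e^{\mu y}u(\ell,y)=(2\pi^2m_h+o(1))S(y),\qquad\int_0^\ell u'(r,0)\dd r\le\int_0^Lu_0+o(1).
\]
\end{lemma}

The next lemma is the only place where the position of the leftmost particle is estimated pointwise. An upper bound turns out to be sufficient.

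\begin{lemma}\label{lem:left}
Let $t\ge\ell$ and fix $a\in\rz$. On $\{t<\tau\}$,
\begin{equation}\label{eq:left}
(1-o(1))\int_{-\infty}^{\gamma_t-a}\!h\le\int_0^\infty\!e^{-\mu y}h(y)\big(1+\kappa e^{-a}Z_{t-\ell}\,y\big)\dd y+CY_{t-\ell}+\cR+o(1),
\end{equation}
where $\cR$ refers to the interval $[t-\ell,t]$. Moreover $\E(e^{p\gamma_t};t<\tau)\le C_p$ for every $p>0$.
\end{lemma}

\begin{proof}
Put $\bar u(r,y):=\int_0^{y^+}e^{\mu x}u(r,x)\dd x$. For $0<y<L$ the function $(\cL-\partial_r)\bar u$ has derivative zero in $y$. It therefore equals its value at $y=0+$, which is $u'(r,0)\ge0$. Apply \eqref{eq:cut} on $[t-\ell,t]$ to all particles and to $f(s,y)=N^{-1}\bar u(t-s,y-a)$. This function is dominated by Lemma \ref{lem:heat}.

The removal term is nonpositive. As there are only $N$ particles, the drift term is at most $\int_0^\ell u'(r,0)\dd r$. At most $C$ particles lie above $L+a-1$, so the terminal value is at least the left-hand side of \eqref{eq:left}. Finally, $\int_0^yS=\mu S(y)+O(\rho(y))$ for $y\ge0$. By Lemma \ref{lem:heat} and (W2), the initial value is $\kappa m_he^{-a}Z_{t-\ell}+O(Y_{t-\ell})+o(1)$. Since $m_h\le\int_0^Lyu_0$, this proves \eqref{eq:left}.

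Now take $a=0$ and $h\le e^{y/2}$ with equality on $[1,L/7]$. Then $e^{\gamma_t/2}\le C(1+|\cR|)$, and Lemma \ref{lem:Q} applies.
\end{proof}

\section{Exponential moments}\label{sec:exp}

We first bound advances and retreats of the front from arbitrary configurations. The supermartingales below are understood after the usual localisation.

\begin{lemma}\label{lem:up}
Let $0<\alpha<1$ and $g_0=0$. Then $\pr(\sup_t(g_t-Ct/L^3)\ge x)\le Ce^{-\alpha x}$ for $x\ge0$.
\end{lemma}

\begin{proof}
Let $P^\theta=\prod_i(1-w(y_i+\theta))$ and $H=\int_\rz e^{-\alpha\theta}(1-P^\theta)\dd\theta$. A translation by $a$ multiplies $H$ by $e^{\alpha a}$. Consider a configuration with $g=0$. By (W1) and (W2) we have $1-P^\theta\ge-CL^{-3}$ for all $\theta$, $1-P^\theta\asymp1$ for $\theta\ge0$, and $|1-P^\theta|\le C(1+|\theta|)e^{\mu\theta}$ for $\theta\le0$. Hence $H\asymp1$.

By \eqref{eq:prod}, the values $\theta<-\gamma$ contribute to $\cA H$ at most
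\[
CNe^{\alpha\gamma}\int_{-\infty}^0e^{-\alpha y}|w(y)|\dd y\le CL^{-3}e^{\alpha\gamma}.
\]
All other values contribute a nonpositive amount. If $\gamma\ge2$, then those in $[-1,0]$, for which $P^\theta\ge1/2$, contribute at most $-cL^{-3}e^\gamma$. As $\alpha<1$, we get $\cA H\le CL^{-3}$.

Thus $H\asymp e^{\alpha g}$ and $\cA H\le CL^{-3}H$ for every configuration. The maximal inequality for the supermartingale $e^{-Ct/L^3}H_t$ gives the claim.
\end{proof}

For retreats we use shorter waves. Note that
\begin{equation}\label{eq:slow}
0\le2(\mu-\mu_{L'})\le21(L-L')L^{-3}\qquad\text{if }0\le L-L'\le7\log L.
\end{equation}

\begin{lemma}\label{lem:crude}
There is an absolute constant $c_1>0$ such that, if $Z_0\ge K\ge1/2$, then for $x\ge0$
\[
\pr\big(g_t\le-x-(7+150t/L^3)\log L\text{ for some }t\ge0\big)\le C_Ke^{-c_1Kx}.
\]
\end{lemma}

\begin{proof}
Let $L'=L-7\log L$, so that $Ne^{-L'}\asymp L^4$. With $\alpha=c_1K$ put
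\[
\tilde P^\theta_t=\prod_i\big(1-\tilde w_{L'}(y_i+\theta+2(\mu-\mu_{L'})t)\big),\qquad H_t=\int_\rz e^{\alpha\theta}\tilde P^\theta_t\dd\theta .
\]
For $y,\theta\ge0$ we have $\varphi_{L'}(y+\theta)\ge c\theta\vartheta_{L'}(y)\ge c\theta w(y)$. So $\tilde P_0^\theta\le e^{-cK\theta}$, and $H_0\le C$ if $c_1$ is small.

Let $\theta_0$ be the value of $\theta$ at which the argument belonging to the leftmost particle vanishes. For $\theta\le\theta_0$ the drift of $\tilde P^\theta$ is nonpositive. Let $\theta=\theta_0+s$ with $s>0$. Since $\varphi_{L'}'\asymp\vartheta_{L'}$ and $\vartheta_{L'}$ is nondecreasing, we have $\varphi_{L'}(y+s)-\varphi_{L'}(y)\ge c\varphi_{L'}(s)$ for $y\ge0$, and $N\varphi_{L'}(s)\ge cL^4s$. So \eqref{eq:prod} gives
\[
\cA\tilde P^\theta\le\tilde P^{\theta_0}e^{-cN\varphi_{L'}(s)}N\big(e^{\varphi_{L'}(s)}-1\big)\le C\tilde P^{\theta_0}e^{-cL^4s}.
\]
Also $H\ge\alpha^{-1}e^{\alpha\theta_0}\tilde P^{\theta_0}$, because $\tilde P^\theta$ is nonincreasing in $\theta$. Hence $\cA H\le CL^{-4}H$.

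By (W5) and \eqref{eq:slow}, $H_t\ge c\exp(-\alpha(g_t+(7+147t/L^3)\log L))$. Apply the maximal inequality to $e^{-Ct/L^4}H_t$.
\end{proof}

The loss of order $\log L$ in Lemma \ref{lem:crude} is too large for our purposes. We remove it by regenerating at suitable configurations. Call a configuration \emph{good} if, in the frame $g$,
\[
\max_iy_i\le L-\tfrac12\log L\qquad\text{and}\qquad U\le L^{-1/4}.
\]
Good configurations form a closed set, and they satisfy $Y\le C/\log L$ in the frame $g$.

\begin{lemma}\label{lem:enter}
From every initial configuration, a good configuration is reached before time $80L^{5/2}$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
Let $g_0=0$. By Lemma \ref{lem:up} and (W4) we can fix $K$ such that $\pr(\tau\le L^{5/2})\le1/400$. The function $f=\rho\,(1-y/L)$ is dominated and satisfies $\cL f=k^2f$ and $U\le2\langle\zeta f,\nu\rangle\le C$. By \eqref{eq:cut} and Lemmas \ref{lem:Q} and \ref{lem:left},
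\[
\E\int_{\ell\wedge\tau}^{L^{5/2}\wedge\tau}(k^2U_s+q_s)\dd s\le C.
\]
So, with probability at least $1-1/400-CL^{-1/10}$, there is a first time before $L^{5/2}$ at which $Z\le K$, $U\le L^{-2/5}$ and $q\le L^{-2}$. At that time $\max_iy_i\le L-\log L+C$. If also $g\ge-\frac1{10}\log L$, then the configuration is good by (W3).

Otherwise we repeat the argument in the new frame $g$. If this happens $80$ times in a row, the front has lost $8\log L$ within time $80L^{5/2}$. By Lemma \ref{lem:crude} with $K=1/2$, this has probability $o(1)$.
\end{proof}

Put $\delta:=10^{-3}$.

\begin{lemma}\label{lem:fine}
Let the initial configuration be good with $g_0=0$. For every $p>0$,
\[
\pr\Big(\inf_{t\le2\delta L^3}g_t\le-2x\Big)\le C_pe^{-px},\qquad0\le x\le\tfrac1{10}\log L.
\]
\end{lemma}

\begin{proof}
Let $K$ be large and $x\ge1$. For integers $j$ let $\tau_j$ be the first time at which $Z\ge K$ in the frame $j$. By (W2), $\tau_{j_0}=0$ for $j_0:=-\lceil\log4K\rceil$. Since $g_{\tau_j}\ge j$, Lemma \ref{lem:up} gives $\pr(\tau_j\le L^3)\le Ce^{-j/2}$.

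Fix $j\ge j_0$ with $\tau_{j+1}>0$. Apply Section \ref{sec:mart} in the frame $j+1$, in which $U_0\le CL^{-1/4}$ by (W3). By \eqref{eq:fluxbd} and Lemmas \ref{lem:Q} and \ref{lem:left}, all moments of
\[
\Xi_j:=L^{1/4-3}\int_0^{\ell\wedge\tau_{j+1}}e^{\gamma_s-j}\dd s+L^{-3}\int_{\ell\wedge\tau_{j+1}}^{L^3\wedge\tau_{j+1}}e^{3(\gamma_s-j)/2}\dd s
\]
are bounded uniformly in $j$.

Let $L'=L-10x$. For $\tau_j\le t\le\tau_{j+1}\wedge2\delta L^3$ put
\[
\tilde P_t=\prod_i\big(1-\tilde w_{L'}(y_i-j-9x+d_t)\big),\qquad d_t=2(\mu-\mu_{L'})(t-\tau_j).
\]
By \eqref{eq:slow}, $0\le d_t\le x/2$. We make three observations.

First, for $y\ge10x$,
\[
\varphi_{L'}(y-9x)\ge cx\,\vartheta_{L'}(y-\tfrac{19}2x)\ge cx\,w(y).
\]
The particles below $j+10x$ contribute $o(1)$ to $Z$ in the frame $j$. Hence $\tilde P_{\tau_j}\le e^{-c_2Kx}$ with an absolute constant $c_2>0$.

Second, \eqref{eq:prod} gives $\cA\tilde P\le B\tilde P$ with
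\[
B=CL^{-3}e^{3x/2}(1+\gamma-j)e^{\gamma-j}1_{\{\gamma-j\ge8x\}}.
\]
After time $\ell$ we use $B\le CL^{-3}e^{-x/2}e^{3(\gamma-j)/2}$. Before time $\ell$ we use $\gamma-j\le5\log L$ and $e^{2x}\le L^{1/5}$. Together these show that $\int B\dd s\le Ce^{-x/2}\Xi_j$.

Third, $g_t\le j-2x$ implies $\tilde P_t\ge c$, by (W5).

The process $\tilde P_t\exp(-\int_{\tau_j}^tB)$ is a supermartingale. So the probability that $g_t\le j-2x$ for some $t\in[\tau_j,\tau_{j+1})$ with $t\le2\delta L^3$ is at most
\[
C\pr(\tau_j\le L^3)e^{-c_2Kx}+\pr(\tau_j\le L^3,\ \Xi_j\ge e^{x/2})\le Ce^{-j/4}(e^{-c_2Kx}+e^{-px}).
\]
The last step uses the Cauchy--Schwarz and Markov inequalities. Sum over $j\ge j_0$ and take $K\ge p/c_2$. The shift by $j_0$ only changes the constant.
\end{proof}

Let $\sigma_0$ be the first time at which the configuration is good. Let $\sigma_{i+1}$ be the first such time not before $\sigma_i+\delta L^3$. By Lemma \ref{lem:enter}, each of the delays $D=\sigma_0/L^3$ and $D=(\sigma_{i+1}-\sigma_i)/L^3-\delta$ satisfies
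\begin{equation}\label{eq:delay}
\E\exp(L^{1/3}D)\le2,
\end{equation}
also conditionally on the past.

\begin{proposition}\label{prop:mom}
For $\beta>-1$ and $m\in\mathbb N$, the expectation $\E\sup_{t\le\sigma_m}e^{-\beta g_t}$ is bounded uniformly in large $N$ and in all good initial configurations with $g_0=0$.
\end{proposition}

\begin{proof}
By the strong Markov property it suffices to take $m=1$. For $\beta<0$ combine Lemma \ref{lem:up}, for some $\alpha\in(|\beta|,1)$, with \eqref{eq:delay} and H\"older's inequality.

Let $\beta>0$ and $W=\sup_{t\le\sigma_1}(-g_t)$. For any fixed $K$ we have $Z_0\ge K$ in the frame $-\log4K$. So Lemma \ref{lem:crude} and \eqref{eq:delay} give $\E e^{2\beta W}\le L^{C_\beta}$. By Lemma \ref{lem:fine} and \eqref{eq:delay}, $\pr(W\ge2x)\le C_pe^{-px}$ for $x\le\frac1{10}\log L$ and every $p$. Therefore, for $p>2\beta$,
\[
\E e^{\beta W}\le C+\big(L^{C_\beta}\,C_pL^{-p/10}\big)^{1/2}.
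\]
This is bounded if $p$ is large.
\end{proof}

\section{Convergence on a fixed number of blocks}\label{sec:block}

Fix $n$, times $0<s_1<\dots<s_d$ and partitions $\pi_1,\dots,\pi_d$ of $[n]$. Consider $n$ particles sampled at time $t$ and the event that their ancestral partition at time $t-s_i\log^3N$ is $\pi_i$ for every $i$. Let $f_N(t)$ be its conditional probability given the $N$-BBM and its genealogy. Let $f_*$ be the probability that the $\Lambda$-coalescent with $\Lambda=(2\pi^2/b)\Beta(1,b)$, restricted to $[n]$, is in the state $\pi_i$ at time $s_i$ for every $i$.

\begin{proposition}\label{prop:block}
Let $\beta=b-1>-1$ and $T=m\delta>s_d$, and put
\[
\Phi:=L^{-3}\int_{s_dL^3}^{TL^3}(f_N(t)-f_*)\dd t .
\]
For every sequence of good initial configurations with $g_0=0$, the variables $g_{\sigma_m}$ converge in distribution to $\xi_T$, and
\[
\E e^{-\beta g_{\sigma_m}}\to e^{TG(\beta)},\qquad\E\big(e^{-\beta g_{\sigma_m}}\Phi\big)\to0.
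\]
\end{proposition}

\begin{proof}
In this proof $\tau$ denotes the minimum of $(T+1)L^3$ and the first time at which $|g|\ge K$. By Proposition \ref{prop:mom}, $\pr(\tau<(T+1)L^3)\le\eps(K)$ with $\eps(K)\to0$ as $K\to\infty$. Before $\tau$ we have $Z\asymp1$ and $\max_iy_i\le L+C$, so that Section \ref{sec:mart} applies. Call a process $\eta$ \emph{negligible} if $\eta_{sL^3}\to0$ in ${\rm d}s\otimes\pr$-measure on $(0,T+1)\times\Omega$.

\vspace{1mm}
\emph{Step 1: error terms.} Since the initial configuration is good, \eqref{eq:fluxbd} and (W3) give
\begin{equation}\label{eq:layer}
L^{-3}\,\E\int_0^{\ell\wedge\tau}(1+|\gamma_s|e^{\gamma_s})\dd s\to0.
\end{equation}
Between $\ell$ and $\tau$ all moments of $e^{\gamma_s}$ are bounded, by Lemma \ref{lem:left}. These two facts provide the uniform integrability needed below. Together with \eqref{eq:ito} for $f=w$ they also give $\E Q_\tau\le C$. Consequently $Y_t$, the integral $\int_{t-\ell}^tq_s\dd s$, the errors $\cR$ on $[t-\ell,t]$, and $\sup_{r\le\ell}|Z_{t-r}-Z_t|$ are negligible.

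\vspace{1mm}
\emph{Step 2: the leftmost particle.} In \eqref{eq:left} take a fixed $h$ with support in $(0,\eps)$ and $\int h=1$. Then $\int h(y)(1+y)e^{-y}\dd y<1$. So the indicator of $\{\kappa Z_{t-\ell}\le e^a,\ \gamma_t\ge a+\eps\}$ is negligible. Letting $a$ run through a fine finite grid shows that $(e^{\gamma}-\kappa Z)^+$ is negligible.

Now consider any colouring. Let $Z^j$ be the contribution of colour $j$ to $Z$, let $\bZ=(Z^j)_j$, and define $\nu^j$ and $I^j$ accordingly. We have $2\pi^2\langle\zeta S,\nu^j\rangle=\kappa Z^j+O(Y)+o(1)$, and the boundary terms in \eqref{eq:flux} are $O(1/\log L)$. Thus
\begin{equation}\label{eq:avg}
L^{-3}\int_\sigma^{\sigma'}\big(e^{\gamma_s}I^j_s-\kappa Z_s^j\big)\dd s\to0\quad\text{in }L^1
\end{equation}
for all stopping times $\sigma\le\sigma'\le\tau$ after the colouring. Take a single colour and combine \eqref{eq:avg} with the upper bound just obtained. It follows that
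\begin{equation}\label{eq:bdry}
e^{\gamma}-\kappa Z\quad\text{is negligible.}
\end{equation}

Relation \eqref{eq:avg} remains true if the integrand is multiplied by a bounded Lipschitz function of $\bZ_s$. To see this, divide time into cells of length $\eps L^3$ and freeze that factor on each cell. By \eqref{eq:ito} for $f=w$ and Doob's inequality, the expected oscillation of $Z^j$ on a cell is at most $C(\E\Delta Q+(\E\Delta Q)^{1/2}+\eps)+o(1)$. Since $\E Q_\tau\le C$, its average over the cells is at most $C\sqrt\eps+o(1)$. By \eqref{eq:bdry} the error caused by freezing is of the same order.

\vspace{1mm}
\emph{Step 3: the martingale problem.} Let the colouring be made at a deterministic time $t_0=t_0(N)$. Let $\sigma'\in[t_0,(T+1)L^3]$ be a stopping time, and assume that $Y_{t_0}\to0$ and $Y_{\sigma'}\to0$ in probability. Apply \eqref{eq:prod} with the shift $\theta_j=\log\lambda_j$ for colour $j$. Before $\tau$, (W1) and (W2) give $P=e^{-\lambda\cdot\bZ}+O(Y)+o(1)$ and
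\[
L^3\cA P=AP\sum_j\lambda_j(\gamma+\log\lambda_j)e^\gamma I^j+o(1)(1+|\gamma|e^\gamma).
\]
In the time integral of this drift we replace $P$ by $e^{-\lambda\cdot\bZ}$. By \eqref{eq:bdry} we then replace $\gamma e^\gamma$ by $e^\gamma\log(\kappa Z)$, and by Step 2 we replace $e^\gamma I^j$ by $\kappa Z^j$. Since $A\kappa=2\pi^2$, the result is the expression in Lemma \ref{lem:lim}(b). This expression and $P$ are bounded independently of $K$, so the stopping can be removed by letting $K\to\infty$. Therefore
\begin{equation}\label{eq:mp}
\E\Big[\Theta\Big(F(\bZ_{\sigma'})-F(\bZ_{t_0})-L^{-3}\int_{t_0}^{\sigma'}\cG F(\bZ_s)\dd s\Big)\Big]\to0
\end{equation}
for $F=e^{-\lambda\cdot z}$ and all uniformly bounded $\mathcal F_{t_0}$-measurable $\Theta$. By Lemma \ref{lem:lim}(c) and the tightness of $\sup_s|\log Z_s|$, relation \eqref{eq:mp} extends to $F\in\mathcal D$.

As $Y$ is negligible, \eqref{eq:mp} with $\sigma'=t_0+sL^3$ holds in $L^1({\rm d}s)$. On each finite-dimensional invariant subspace of $\mathcal D$ it is a linear integral equation with vanishing error. Gronwall's lemma and one more application of \eqref{eq:mp} give
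\begin{equation}\label{eq:semi}
\E[\Theta F(\bZ_{\sigma'})]-\E[\Theta\,(e^{s\cG}F)(\bZ_{t_0})]\to0,\qquad F\in\mathcal D,
\end{equation}
whenever $(\sigma'-t_0)/L^3\to s$ in probability. Here $e^{s\cG}$ is the semigroup of the process of Section \ref{sec:lim}, and the class $\mathcal D$ determines laws.

\vspace{1mm}
\emph{Step 4: sampling.} Call a sequence of times $t$ \emph{typical} if $t\ge2\ell$ and
\[
Y_t,\qquad Y_{t-\ell},\qquad\int_{t-\ell}^tq_s\dd s,\qquad\int_0^\ell\omega(r)\,|e^{\gamma_{t-r}}-\kappa Z_{t-r}|\,e^{\gamma_{t-r}}\dd r
\]
tend to $0$ in probability. These four processes are negligible by Steps 1 and 2, and they do not involve colours. Let $t$ be typical, take any colouring made before $t-\ell$, and let $N^j_t$ be the number of particles of colour $j$. We claim that
\begin{equation}\label{eq:sample}
N^j_t/N-Z^j_t/Z_t\to0\quad\text{in probability.}
\end{equation}

By \eqref{eq:ito} for $f=w$, the oscillation of $Z^j$ on $[t-\ell,t]$ tends to $0$ in probability. Fix $a$ and $h\le1$ with $\int ye^{-y}h(y)\dd y\ge1-\eps$. Apply \eqref{eq:cut} to colour $j$ and $f(s,y)=N^{-1}e^{\mu(y-a)}u(t-s,y-a)$. By Lemma \ref{lem:heat} this function is dominated. It satisfies $(\partial_s+\cL)f=0$ and $f(t,\cdot)\le1/N$ on $(-\infty,L+a]$. It is nonpositive on $[a-L,a]$, and $N|f|\le CLe^{-\mu L}$ further to the left. Hence, on $\{t<\tau\}$,
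\[
\frac{N^j_t}N\ge\kappa m_he^{-a}Z^j_{t-\ell}-C\int_0^\ell\omega(r)(\gamma_{t-r}-a)^+e^{\gamma_{t-r}}\dd r-CY_{t-\ell}-|\cR|-o(1).
\]
On the event $\{e^{a-\eps}\le\kappa Z_{t-\ell}\le e^a\}$ all subtracted terms tend to $0$ in probability. There $N_t^j/N$ is asymptotically at least $(1-\eps)e^{-\eps}Z^j_t/Z_t$. Finitely many such events cover $\{t<\tau\}$, and $\eps$ is arbitrary. Both $(N_t^j/N)_j$ and $(Z_t^j/Z_t)_j$ are probability vectors, so these lower bounds imply \eqref{eq:sample}.

\vspace{1mm}
\emph{Step 5: the genealogy.} It suffices to prove the proposition along a subsequence of any given subsequence. We may thus assume that for almost every $s\in(s_d,T)$ the times $t=sL^3$ and $t-s_i\log^3N$, $i\le d$, are typical. Fix such an $s$ and an integer $M$.

At each time $t-s_i\log^3N$ give every particle a new independent label, uniform on $[M]$. The colour of a particle is the list of labels it has inherited. Each labelling splits every $Z^j$ into $M$ asymptotically equal parts, because the conditional variances are at most $q\le CY$. Perform the same splittings in the limiting process, at the times $s-s_i$. Successive applications of \eqref{eq:semi}, starting at time $0$ with $Z_0=1/2$, show that $\bZ_t\to\frac12e^{\xi_s}p_s$ in distribution. By \eqref{eq:sample} the colours of the sample are asymptotically drawn independently from $p_s$.

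The configuration at time $\sigma_m$ is good, and $\sigma_m/L^3\to T$ in probability. So $Y_{\sigma_m}\to0$ and, by (W2), $g_{\sigma_m}-\log(2Z_{\sigma_m})\to0$ in probability. Apply \eqref{eq:semi} once more between $t$ and $\sigma_m\wedge(T+1)L^3$, with $\Theta$ depending on the sample. This gives joint convergence of $g_{\sigma_m}$ and the colours of the sample to $\xi_T$ and the colours of a sample from $p_s$.

In both models the partition induced by the $i$-th label equals the $i$-th ancestral partition, except with probability at most $n^2/M$. Letting $M\to\infty$ gives joint convergence of $g_{\sigma_m}$ and the ancestral partitions. By Proposition \ref{prop:mom} the variables $e^{-\beta g_{\sigma_m}}$ are uniformly integrable. Lemma \ref{lem:lim}(a) now yields $\E e^{-\beta g_{\sigma_m}}\to e^{TG(\beta)}$ and $\E(e^{-\beta g_{\sigma_m}}f_N(sL^3))\to e^{TG(\beta)}f_*$. Integration over $s$ completes the proof.
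\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:ld}}\label{sec:proof}

All particles now start at $0$. Write $t=t_N$ and $n_N=t/L^3$, so that $L=o(n_N)$. By (W4),
\begin{equation}\label{eq:Rg}
R(t)-\bar v_Nt=g_t+o(n_N).
\end{equation}
Put $\bar f_N:=t^{-1}\int_0^tf_N(s)\dd s$. Proposition \ref{prop:block} holds for every sequence of good configurations, so its conclusions are uniform over them.

\begin{lemma}\label{lem:ub}
For $T=m\delta>s_d$ and $|\eps|\le1/T$,
\[
\limsup_{N\to\infty}\frac1{n_N}\log\E\exp\big(-\beta g_t+\eps n_N(\bar f_N-f_*)\big)\le G(\beta)+\eps^2T+\frac{|\eps|s_d}T.
\]
\end{lemma}

\begin{proof}
Cut time at $\sigma_0,\sigma_m,\sigma_{2m},\dots$. The exponent minus $n_NG(\beta)$ is a sum of contributions of the pieces. Consider a piece $[\sigma_{im},\sigma_{(i+1)m}]$ that is completed by time $t$. Let $(T+D)L^3$ be its length and $\Delta$ the increment of $g$. Let $\Phi$ be the variable of Proposition \ref{prop:block} for this piece. With $M=|G(\beta)|+|\eps|$, the contribution of the piece is at most
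\[
-\beta\Delta+\eps\Phi-TG(\beta)+MD+|\eps|s_d .
\]
Since $|\Phi|\le T$, we have $e^{\eps\Phi}\le1+\eps\Phi+\eps^2T^2$. By \eqref{eq:delay} and Propositions \ref{prop:mom} and \ref{prop:block}, the exponential of this bound has conditional expectation at most $(1+\eps^2T^2+o(1))e^{|\eps|s_d}$ given $\mathcal F_{\sigma_{im}}$.

For the piece containing $t$ we take the supremum over the piece. The corresponding conditional expectation is at most $C$, by Proposition \ref{prop:mom} and \eqref{eq:delay}. For the initial piece $[0,\sigma_0]$ it is at most $e^{CL}$. This follows from \eqref{eq:delay} and Lemmas \ref{lem:up} and \ref{lem:crude}, because $g_0\le0$ and $Z_0\ge cN$ in the frame $-L$. At most $n_N/T$ pieces are completed by time $t$. Summing over their possible number gives the claim.
\end{proof}

Note that $\mathcal I(b)=-\beta c_b-G(\beta)$. Thus $\mathcal I(b)$ is the Cram\'er rate of $\xi$ at the point $c_b$.

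\begin{lemma}\label{lem:lb}
For all $b>0$ and $\eta>0$,
\[
\liminf_{N\to\infty}\frac1{n_N}\log\pr(|g_t-c_bn_N|\le\eta n_N)\ge-\mathcal I(b).
\]
\end{lemma}

\begin{proof}
Let $\eps>0$. By Cram\'er's theorem, $\pr(|\xi_T-c_bT|<\eta T/2)\ge2e^{-T(\mathcal I(b)+\eps)}$ for large $T=m\delta$. Use the pieces of the preceding proof, and require of a piece that $|\Delta-c_bT|<\eta T/2$, that $D\le L^{-1/4}$, and that $g$ oscillates by at most $M$. Take $M$ large. By \eqref{eq:delay} and Propositions \ref{prop:mom} and \ref{prop:block}, these requirements have conditional probability at least $e^{-T(\mathcal I(b)+\eps)}$.

Impose them on the first $\lceil n_N/T\rceil$ pieces. Require also that $\sigma_0\le L^3$ and $|g_{\sigma_0}|\le CL$, which has probability at least $1/2$. Then $|g_t-c_bn_N|\le\eta n_N$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ld}]
By \eqref{eq:Rg} we may replace $R(t)-\bar v_Nt$ by $g_t$. Lemma \ref{lem:ub} with $\eps=0$ gives the upper bound in the first assertion. Lemma \ref{lem:lb} gives the lower bound, since $-\beta c_b-\mathcal I(b)=G(\beta)$.

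For the second assertion note that
\begin{equation}\label{eq:cheb}
1_{E_N}\le\exp\big(-\beta g_t+(\beta c_b+o(1))n_N\big).
\end{equation}
This yields the upper bound $\beta c_b+G(\beta)=-\mathcal I(b)$. If $b=1$, then $\pr(E_N)=1$. Otherwise choose $b'$ close to $b$ with $\beta(c_{b'}-c_b)<0$. For small $\eta$ and large $N$, the event $E_N$ contains the event of Lemma \ref{lem:lb} for $b'$. The lower bound follows from the continuity of $\mathcal I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $0<\eta<1$. Choose $T=m\delta\ge4s_d/\eta$ and apply Lemma \ref{lem:ub} with $\eps=\pm\eta/(4T)$. Markov's inequality gives
\[
\limsup_{N\to\infty}\frac1{n_N}\log\E\big(e^{-\beta g_t};\,|\bar f_N-f_*|>\eta\big)\le G(\beta)-\frac{\eta^2}{8T}.
\]
Combine this with Theorem \ref{thm:ld}, using \eqref{eq:Rg} for the weighted law and \eqref{eq:cheb} for the conditioned law. In both cases $\pr_N^b(|\bar f_N-f_*|>\eta)\to0$.

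The variable $\bar f_N$ is the conditional probability, given the process, that $\Pi_N(2\pi^2s_i/b)=\pi_i$ for all $i$. The number $f_*$ is the probability of the same event for the $\Beta(1,b)$-coalescent. This proves the second assertion, and the first follows by bounded convergence.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:wave}]
In the phase plane of $V''-2\mu V'+V-V^2=0$ the point $(1,0)$ is a saddle. Let $V_\mu$ be the solution on the branch of its stable manifold with $V<1$, normalised to increase from $1/2$ to $1$ on $[0,\infty)$. For $\mu=1$ this is the classical monotone wave, which tends to $0$ at $-\infty$ \cite{McK}. At the origin both eigenvalues have real part $\mu$. By continuous dependence on $\mu$ we get, uniformly for $\mu\le1$ close to $1$,
\[
|V_\mu(x)|+|V_\mu'(x)|\le Ce^{0.9x},\qquad x\le0.
\]
For the same reason $V_\mu'/(1-V_\mu)\asymp1$ on every fixed half-line $[-r,\infty)$, once $\mu$ is close enough to $1$.

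The function $e^{-\mu x}V_\mu$ solves $f''+k^2f=e^{-\mu x}V_\mu^2$ and vanishes at $+\infty$ together with its derivative. Hence
\[
e^{-\mu x}V_\mu(x)=\int_x^\infty k^{-1}\sin(k(s-x))\,e^{-\mu s}V_\mu(s)^2\dd s .
\]
Write $\int_\rz e^{(ik-\mu)s}V_\mu(s)^2\dd s=J_\mu e^{ikx_\mu}$ with $J_\mu>0$ and $|kx_\mu|$ minimal. By dominated convergence, as $\mu\to1$,
\[
J_\mu\to J:=\int_\rz e^{-s}V_1^2\dd s>0,\qquad x_\mu\to x_1:=J^{-1}\int_\rz se^{-s}V_1^2\dd s .
\]
Extending the integral in the formula for $V_\mu$ to $\rz$ gives
\[
V_\mu(x)=J_\mu k^{-1}e^{\mu x}\sin(k(x_\mu-x))+O(e^{1.8x}),\qquad x\le x_\mu+1,
\]
and this expansion may be differentiated once. For $\mu=1$ it reads $V_1(x)=J(x_1-x)e^x+O(e^{1.8x})$, so that $A=Je^{x_1}$.

Put $A_{L'}=J_\mu e^{\mu x_\mu}$. Then $V_\mu(y-L'+x_\mu)=A_{L'}S(y)+O(e^{1.8(y-L')})$. This function has a zero within $O(e^{-0.8L'})$ of the origin, and we define $w$ by translating that zero to $0$. The translation changes $S$ and $S'$ by $O(L'e^{-0.8L'}\rho)$, which gives the stated approximation.

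Finally $S'=\rho\,(\mu k^{-1}\sin ky+\cos ky)\asymp\vartheta$ on $[0,L'-3]$. So $\varphi'\asymp\vartheta$ on $[0,L'-r]$ for a large fixed $r$. On $[L'-r,\infty)$ this follows from the bound on $V_\mu'/(1-V_\mu)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:heat}]
We have
\[
u(r,y)=\frac2L\sum_{j\ge1}e^{-(j^2-1)k^2r}\,\hat u_j\sin jky,\qquad|\hat u_j|\le Cjk,\qquad\hat u_1=km_h.
\]
Termwise differentiation gives $|u'|\le C(r^{-3/2}+L^{-3})$. For $r\le1$ the maximum principle gives $|u'|\le C$. The formula for $u(\ell,\cdot)$ follows from $|\sin jky|\le j|\sin ky|$ and $k^2\ell=\pi^2\log L$.

It remains to bound $u'$ on $[L/3,L]$ for $r\le L^2$. Let $p_r$ be the heat kernel on $\rz$, which satisfies $|p_r''(x)|\le C|x|^{-3}$ for all $r$. By the method of images,
\[
u'(r,y)=e^{k^2r}\sum_{i\in\mathbb Z}\int_0^{L/6}\big[p_r'(y+2iL-x)-p_r'(y+2iL+x)\big]u_0(x)\dd x .
\]
For $L/3\le y\le L$ the bracket is at most $Cx((|i|+1)L)^{-3}$ in absolute value. Hence $|u'|\le CL^{-3}$.

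For the last claim put $J(r)=\int_0^Lu(r,y)\chi(y)\dd y$. Integration by parts and \eqref{eq:chi} give $J'(r)=-u'(r,0)+2k^2m_h/L$. Since $J(0)\le\int_0^Lu_0$ and $|J(\ell)|\le C/L$, integration over $[0,\ell]$ completes the proof.
\end{proof}

\end{document}
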